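\documentclass[envcountsame]{llncs}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}

\begin{document}
\spnewtheorem{fact}[theorem]{Fact}{\bfseries}{\itshape}
\newcommand{\OPT}{\mathit{OPT}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}

\title{Approximation schemes for node-weighted prize-collecting Steiner tree and Steiner forest on planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\pagestyle{plain}
\maketitle

\begin{abstract}
We give a polynomial-time approximation scheme (PTAS) for the Node-weighted Prize-collecting Steiner Tree problem (NWPCST) on planar graphs. The best previous ratio was $2.88+\epsilon$, due to Byrka, Lewandowski and Moldenhauer, and even without penalties it was $2.4$. The scheme builds no spanner. It cuts the graph along connected separators that are cheap compared with the part of an approximate solution behind them. It then solves each piece by dynamic programming over intervals of a walk around that solution. We extend the method to a PTAS for Node-weighted Steiner Forest (NWSF) on planar graphs.
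\end{abstract}

\section{Introduction}

Steiner problems ask for a cheap subgraph that links given terminals. When the costs are placed on nodes, a single purchase can serve any number of incident edges. Node weights can simulate edge weights by subdivision, and in general graphs they can also encode Set Cover. In the prize-collecting version, a terminal may be left out in exchange for a penalty.

On planar graphs the node-weighted problems have constant-factor approximations. We show that for trees, with or without penalties, and for forests without penalties, the constant can be brought arbitrarily close to~$1$.

\subsection{Previous work}

Planar Steiner Tree is strongly NP-hard~\cite{GJ}. With edge weights there are approximation schemes for Steiner Tree~\cite{BKM}, Steiner Forest~\cite{BHM} and Prize-collecting Steiner Tree~\cite{PCplanar}, while Prize-collecting Steiner Forest is APX-hard~\cite{PCplanar}. These schemes rely on a spanner, that is, a light subgraph containing a nearly optimal solution. A recent metric embedding of Le~\cite{Le} gives randomized schemes for the edge-weighted tree problems on all minor-free classes.

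With node weights, the right ratio in general graphs is logarithmic~\cite{KR}. For planar Steiner Tree and Steiner Forest, Demaine, Hajiaghayi and Klein~\cite{DHK} proved that the primal-dual method achieves ratio~$6$. This was lowered to $3$ by Moldenhauer~\cite{Mol} and to $2.4$ by Berman and Yaroslavtsev~\cite{BY}.

The closest work to ours is by Byrka, Lewandowski and Moldenhauer~\cite{BLM}. For planar NWPCST they gave a Lagrangian-multiplier-preserving (LMP) $3$-approximation and combined it with threshold rounding to reach $2.88+\epsilon$. They also gave a $4$-approximation for the prize-collecting forest problem.

Byrka et al.~\cite{Map} obtained a PTAS for the special node-weighted instances that arise from map graphs. They left the general planar case open and explained how heavy vertices of high degree defeat the known spanner constructions. Kisfaludi-Bak and Marx~\cite{KBM} also note that the planar schemes require uniform vertex weights. To our knowledge, the ratios $2.4$ and $2.88+\epsilon$ have not been improved. Table~\ref{tab} compares them with our results.

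\begin{table}
\centering
\begin{tabular}{|l|c|c|c|}
\hline
 & \textbf{Edge-weighted} & \multicolumn{2}{c|}{\textbf{Node-weighted}}\\
\cline{3-4}
 & & previous & this paper\\
\hline
Tree & PTAS \cite{BKM} & $2.4$ \cite{BY} & \textbf{PTAS}\\
Prize-collecting tree & PTAS \cite{PCplanar} & $2.88+\epsilon$ \cite{BLM} & \textbf{PTAS}\\
Forest & PTAS \cite{BHM} & $2.4$ \cite{BY} & \textbf{PTAS}\\
Prize-collecting forest & APX-hard \cite{PCplanar} & $4$ \cite{BLM} & ---\\
\hline
\end{tabular}
\smallskip
\caption{Steiner problems on planar graphs.}
\label{tab}
\end{table}

\subsection{Our contribution}

Throughout, $n$ is the number of vertices, and running times omit a fixed polynomial in the encoding length.

\begin{theorem}\label{thm:tree}
For every $\epsilon\in(0,1]$, NWPCST on planar graphs has a deterministic $(1+\epsilon)$-approximation algorithm with running time $n^{O(1/\epsilon^4)}$.
\end{theorem}

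\begin{theorem}\label{thm:forest}
For every $\epsilon\in(0,1]$, NWSF on planar graphs has a deterministic $(1+\epsilon)$-approximation algorithm with running time $n^{O(1/\epsilon^{10})}$.
\end{theorem}

Unless $\mathrm{P}=\mathrm{NP}$, neither problem has a fully polynomial scheme, and the common generalization, prize-collecting forest, has no PTAS. So the same planar problems in Table~\ref{tab} admit a PTAS with node weights as with edge weights. Our guarantees are relative to the integral optimum and are not LMP. We leave open whether time $f(\epsilon)\,n^{O(1)}$ is possible, and whether the theorems extend to minor-free graphs.

The algorithm starts from a light connected set $S$ containing the terminals, which we call a scaffold. Whenever a connected separator encloses a part of $S$ much heavier than itself, we pay for the separator and treat its two sides separately. When no such separator remains, little of $S$ can lie behind many nested layers of $S$ and the optimum, because one of those layers would be cheap. Hence some nearly optimal solution forms only a few layers together with $S$. We never compute these layers. Their existence lets us assemble that solution from parts whose terminals form a few intervals of a walk around $S$, and a dynamic program tries all such parts.

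Several ingredients have earlier sources. Cycles that are cheap relative to the weight they enclose were used for planar bisection by Fox, Klein and Mozes~\cite{FKM}. Cheap separators were used for weighted connected domination by Cohen-Addad et al.~\cite{CCKMM}. Paying for a light layer goes back to Baker~\cite{Baker} and Klein~\cite{Klein}. Dynamic programming over intervals of terminals appears in~\cite{EMV}. Using a known solution whose union with the optimum has small width is an idea from the exact algorithms of Klein and Marx~\cite{KM} and of Marx, Pilipczuk and Pilipczuk~\cite{MPP}. Inflating penalties to identify the relevant terminals comes from~\cite{PCplanar}. For forests we adapt the prize-collecting clustering of Bateni, Hajiaghayi and Marx~\cite{BHM}, and we follow their strategy of restricting the partitions that the dynamic program considers.

Section~\ref{sec:scheme} assumes that a scaffold is given, and Section~\ref{sec:round} finds one. The dynamic program is in Appendix~\ref{app:dp}, and Theorem~\ref{thm:forest} is proved in Appendix~\ref{app:forest}.

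\section{The approximation scheme for a given scaffold}\label{sec:scheme}

An instance of NWPCST is a graph $G=(V,E)$ with a root $r$, weights $w\ge0$ and penalties $\pi\ge0$ on the vertices. A vertex set is \emph{connected} if it induces a connected subgraph. A \emph{solution} is a connected set $F\ni r$, and its cost is
\[
c(F)=w(F)+\pi(V\setminus F).
\]
The least cost is $\OPT$. We may assume that $G$ is connected and $w(r)=0$, since the costs removed by these assumptions are paid by every solution. Vertices with positive penalty are \emph{terminals}. We write $\Gamma(X)$ for the set of vertices outside $X$ that have a neighbor in $X$. A \emph{scaffold} is a connected set $S$ of finite weight containing $r$ and all terminals.

A \emph{corner} of a plane graph is the angle between two consecutive edge ends at a vertex. Each corner belongs to one face. We call a connected plane multigraph, possibly with loops, \emph{triangulated} if every face has length at most three. Any two vertices of a face are then equal or adjacent. We triangulate the input by placing in each face a vertex of weight $\infty$ and penalty $0$, joined to all corners of that face. This does not change the solutions of finite cost.

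To \emph{contract} a connected set, we contract the edges of one of its spanning trees, keep all other edges, and give the new vertex weight~$0$. Faces can only get shorter, so the graph stays triangulated.

In this section $G$ is triangulated and a scaffold $S$ is given. We fix $\delta\in(0,1]$ and an integer $k\ge1$, and put
\[
\gamma=(1+1/\delta)/k .
\]

\subsection{Algorithm}

A \emph{pocket} is a nonempty set $K\subseteq V\setminus\{r\}$ such that both $K$ and $V\setminus K$ are connected. Its \emph{rim} $\partial K$ consists of the vertices of $K$ with a neighbor outside $K$. Its \emph{core} is $K^\circ=K\setminus\partial K$. The pocket is \emph{cheap} if
\[
w(\partial K)<\delta\, w(S\cap K^\circ).
\]
An instance without a cheap pocket is \emph{firm}. Note that if $R\ni r$ is connected, then every component of $G-R$ is a pocket.

\begin{fact}\label{fact:rim}
The rim of a pocket is connected.
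\end{fact}
\begin{proof}
Both sides of the cut between $K$ and $V\setminus K$ are connected, so its edges form a cycle in the dual graph. Consecutive edges of this cycle lie on a common face. Their ends in $K$ are therefore equal or adjacent. These ends make up the rim. \qed
\end{proof}

\begin{lemma}\label{lem:find}
In polynomial time we can either report that the instance is firm, or find a cheap pocket whose core contains no cheap pocket.
\end{lemma}
\begin{proof}
Let $Y\subseteq V\setminus\{r\}$ have a connected complement. We first show how to find a cheap pocket inside $Y$ if there is one. Minimize
\[
g(I)=w(\Gamma(I))-\delta\,w(S\cap I)\qquad\text{subject to } I\cup\Gamma(I)\subseteq Y .
\]
This is a minimum cut problem. Take nodes $a_v,b_v$ for each $v\in V$, and the following arcs:
\begin{itemize}
\item from the source to $a_v$, with capacity $\delta w(v)$, for $v\in S$;
\item from $b_v$ to $a_v$, with capacity $w(v)$;
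\item from $a_v$ to $b_u$, with infinite capacity, when $u$ equals or is adjacent to $v$;
\item from $b_v$ to the sink, with infinite capacity, for $v\notin Y$.
\end{itemize}
If $I$ is the set of $v$ with $a_v$ on the source side, then the best such cut has capacity $\delta w(S)+g(I)$ when $I$ is feasible, and infinite capacity otherwise.

A cheap pocket $K\subseteq Y$ gives $g(K^\circ)<0$. Conversely, suppose that $g(I)<0$, and let $R$ be the component of $r$ in $G-(I\cup\Gamma(I))$. Then $R\supseteq V\setminus Y$, so the components of $G-R$ are disjoint pockets inside $Y$. Their rims lie in $\Gamma(I)$ and their cores cover $I$. Hence one of them is cheap.

Start with $Y=V\setminus\{r\}$. Whenever a cheap pocket $K$ is found, repeat with $Y=K^\circ$, which is smaller and again has a connected complement. Return the last pocket found. \qed
\end{proof}

Firm instances are solved by the dynamic program of Lemma~\ref{lem:dp} below. If the instance is not firm, we take the pocket $K$ of Lemma~\ref{lem:find} and proceed as follows.
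\begin{enumerate}
\item Form the \emph{inner instance} $G_\inn$ by contracting $V\setminus K^\circ$ to a root $r_\inn$ of penalty~$0$. Its scaffold $S_\inn$ is the image of $S$. Its pockets are the pockets of $G$ inside $K^\circ$, with the same rims, so it is firm. Compute a solution $F_\inn$ by the dynamic program, and replace it by $\{r_\inn\}$ if that is cheaper.
\item Form the \emph{outer instance} $G_\out$ by contracting $K$ to a vertex $v_K$ with penalty
\[
\pi(v_K)=\pi(K)-c_\inn(F_\inn)\ge0 .
\]
Its scaffold $S_\out$ is the image of $S$. It contains $v_K$, because a cheap pocket meets $S$. Compute a solution $F_\out$ recursively.
\item If $v_K\notin F_\out$, return $F=F_\out$. Otherwise return
\begin{equation}\label{eq:glue}
F=(F_\out\setminus\{v_K\})\cup\partial K\cup(F_\inn\setminus\{r_\inn\}).
\end{equation}
\end{enumerate}
Here $c_\inn$ and $c_\out$ are the cost functions of the two instances. Every edge of $G$ leaving $K^\circ$ or entering $K$ ends on the rim. So the set in~\eqref{eq:glue} is connected by Fact~\ref{fact:rim}. A cheap pocket has at least two vertices, so there are fewer than $n$ recursive calls.

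\subsection{Analysis}

\begin{theorem}\label{thm:additive}
The algorithm runs in time $n^{O(k)}$. Its output $F$ satisfies, for every solution $O$,
\[
c(F)\le c(O)+\delta\,w(S)+\gamma\,\bigl(w(S)+w(O)\bigr).
\]
\end{theorem}

We first treat firm instances. It is convenient to have curves in the plane available as paths. Let $\hat G$ be obtained from $G$ by subdividing every edge with a vertex of weight $0$, and then placing in every face a \emph{face vertex} of weight $\infty$ joined to all its corners. The new vertices have no penalty. The graph $\hat G$ is triangulated, and solutions of finite cost translate between $G$ and $\hat G$ without changing their cost.

Fix a spanning tree of $G[S]$, and let $T$ be its subdivision in $\hat G$. A set $A\subseteq V(\hat G)$ is \emph{$d$-shallow} if every vertex of $\hat G$ is joined to $r$ by a path containing at most $d$ vertices of $A$.

\begin{lemma}\label{lem:shallow}
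Let the instance be firm, and let $O\subseteq V$ be any set of finite weight. There are sets $F\subseteq A\subseteq V(\hat G)$ such that
\begin{enumerate}
\item[(i)] $A$ contains $V(T)$, is $(2k+2)$-shallow, and has $w(A)\le w(S)+w(O)$;
\item[(ii)] $S\cap O\subseteq F$, and vertices of $S$ connected in $G[O]$ are connected in $\hat G[F]$;
\item[(iii)] $w(F)\le w(O)+\gamma\,(w(S)+w(O))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $U=S\cup O$. Let $\ell(v)$ be the least number of vertices of $U\setminus\{r\}$ on a path of $G$ from $r$ to $v$, counting $v$. The layers $L_j=\{v\in U:\ell(v)=j\}$ are disjoint, so we can fix $j\in\{1,\dots,k\}$ with $w(L_j)\le w(U)/k$.

The set $R=\{v:\ell(v)<j\}$ is connected and contains $r$, and $\Gamma(R)\subseteq L_j$. Thus the components $K$ of $G-R$ are pockets whose rims are disjoint subsets of $L_j$. Define
\[
F_0=(O\cap R)\cup\bigcup_K\bigl(\partial K\cup(S\cap K)\bigr),\qquad W=\{v\in U:\ell(v)\le j\}.
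\]
Let $H$ be the union of $G[W]$ and the fixed spanning tree of $G[S]$. Then $F_0\subseteq V(H)\subseteq U$. Let $A$ and $F$ be the vertex sets of the subdivisions of $H$ and $H[F_0]$, respectively.

No pocket is cheap, so $w(S\cap K^\circ)\le w(\partial K)/\delta$ for each $K$. Hence $w(F)\le w(O)+(1+1/\delta)\,w(L_j)$, which gives~(iii).

For (ii), clearly $S\cap O\subseteq F_0$. Each set $\partial K\cup(S\cap K)$ is connected in $H$. Indeed, the rim is connected in $G[W]$, and the tree path from a vertex of $S\cap K$ to $r$ stays in $S\cap K$ until it meets the rim. Now take a path in $G[O]$ between two vertices of $S$. Each maximal subpath inside a pocket $K$ has both ends in $\partial K\cup(S\cap K)$ and can be rerouted through this set. All other edges of the path have both ends in $W\cap F_0$.

In (i), only shallowness needs proof. Every $v\in W$ is joined to $r$ by a path of $G$ with at most $k+1$ vertices of $U$. This path has at most $k$ edges of $H$, so its subdivision has at most $2k+1$ vertices of $A$.

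Now let $x$ be any vertex of $\hat G$. It equals or is adjacent to a face vertex. A tree does not separate the plane, so from that face of $G$ we can walk to a face incident with $r\in W$, crossing only edges outside the spanning tree of $G[S]$. Stop at the first face incident with some $v\in W$. No edge crossed so far has an end in $W$, so none belongs to $H$. This gives a walk in $\hat G$ from $x$ to $v$ with no inner vertex in $A$. Continuing from $v$ to $r$, we meet at most $2k+2$ vertices of $A$ in total. \qed
\end{proof}

The algorithm does not know $A$. The next lemma, proved in Appendix~\ref{app:dp}, shows that knowing $T$ is enough.

\begin{lemma}\label{lem:dp}
In time $n^{O(k)}$ we can compute a solution that costs no more than any solution $F$ of $\hat G$ for which $V(T)\cup F$ is $(2k+2)$-shallow.
\end{lemma}

\begin{proof}[of Theorem~\ref{thm:additive}]
The running time follows from Lemmas~\ref{lem:find} and~\ref{lem:dp}. For the cost bound we may assume that $O$ has finite weight.

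Suppose that the instance is firm, and apply Lemma~\ref{lem:shallow} to $O$. All terminals lie in $S$, so the component of $r$ in the resulting set contains every terminal of $O$. By Lemma~\ref{lem:dp}, the output satisfies
\begin{equation}\label{eq:firm}
c(F)\le c(O)+\gamma\,(w(S)+w(O)).
\end{equation}

For the general case we use induction on the number of vertices. If $v_K\in F_\out$, then $c(F)=c_\out(F_\out)+c_\inn(F_\inn)+w(\partial K)$. If $v_K\notin F_\out$, the definition of $\pi(v_K)$ gives $c(F)=c_\out(F_\out)+c_\inn(F_\inn)$. Since $K$ is cheap, in both cases
\begin{equation}\label{eq:a}
c(F)\le c_\out(F_\out)+c_\inn(F_\inn)+\delta\,w(S_\inn).
\end{equation}
Let $O_\inn$ and $O_\out$ be the images of $O$. They are solutions of the two instances, and
\[
w(O_\inn)+w(O_\out)\le w(O),\qquad w(S_\inn)+w(S_\out)\le w(S).
\]
We claim that
\begin{equation}\label{eq:b}
c_\out(O_\out)+c_\inn(F_\inn)\le c(O)+\gamma\,(w(S_\inn)+w(O_\inn)).
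\end{equation}
If $O$ misses $K$, the left side equals $c(O)$. If $O$ meets $K$, then $c_\out(O_\out)+c_\inn(O_\inn)\le c(O)$, and we apply~\eqref{eq:firm} to the inner instance. Finally, by induction,
\[
c_\out(F_\out)\le c_\out(O_\out)+\delta\,w(S_\out)+\gamma\,(w(S_\out)+w(O_\out)).
\]
Adding this to \eqref{eq:a} and \eqref{eq:b} proves the theorem. \qed
\end{proof}

\section{Finding a scaffold by threshold rounding}\label{sec:round}

Connecting all terminals may cost far more than $\OPT$. We therefore look for a light connected set that contains almost all the penalty an optimal solution avoids. We work in the original planar graph. As in~\cite{BLM}, we may assume that terminals have weight zero, by moving each penalty to a new pendant vertex of weight zero.

\subsection{The linear program}

We use the relaxation that is rounded in~\cite{BLM}, with penalties multiplied by $1/\epsilon$. Here $t$ ranges over the terminals.
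\begin{align*}
\min\ & \sum_{v}w(v)\,x_v+\frac1\epsilon\sum_{t}\pi(t)\,z_t && (LP_\epsilon)\\
\text{s.t. } & \sum_{v\in\Gamma(X)}x_v+z_t\ge1 && \forall X\subseteq V\setminus\{r\},\ t\in X\\
& x,z\ge0
\end{align*}
Its separation problem is a minimum vertex cut problem, so it can be solved in polynomial time.

We also use the guarantee of the primal-dual algorithm of~\cite{DHK}; the better constants of~\cite{Mol,BY} are not needed. Let $G$ be planar and let $Q\cup\{r\}$ have weight zero. In polynomial time, that algorithm finds a connected set containing $Q\cup\{r\}$ of weight at most $6\sum_v w(v)x_v$, for every $x\ge0$ that satisfies $\sum_{v\in\Gamma(X)}x_v\ge1$ whenever $X\subseteq V\setminus\{r\}$ meets $Q$.

\begin{lemma}\label{lem:scaffold}
In polynomial time we can find a connected set $S\ni r$ such that $w(S)\le12\,\OPT/\epsilon$ and $\pi(O\setminus S)\le2\epsilon\,\OPT$ for every optimal solution $O$.
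\end{lemma}
\begin{proof}
Let $(x,z)$ be optimal for $LP_\epsilon$. The incidence vectors of $O$ and $V\setminus O$ are feasible, so the value of $(x,z)$ is at most $\OPT/\epsilon$. Let $Q=\{t:z_t\le1/2\}$. The vector $2x$ satisfies the constraints above for $Q$. We thus obtain a connected set $S\supseteq Q\cup\{r\}$ with $w(S)\le12\,\OPT/\epsilon$.

Now add $1$ to $x_v$ for all $v\in O$, and set $z_t=0$ for all $t\in O$. The result is feasible, because $O$ connects each of its terminals to $r$. Optimality of $(x,z)$ gives
\[
\frac1\epsilon\sum_{t\in O}\pi(t)z_t\le w(O).
\]
Every terminal outside $S$ has $z_t>1/2$, so $\pi(O\setminus S)\le2\epsilon\,w(O)$. \qed
\end{proof}

\subsection{Combining the two algorithms}

\begin{proof}[of Theorem~\ref{thm:tree}]
Compute $S$ by Lemma~\ref{lem:scaffold} and set all penalties outside $S$ to zero. Call the new cost function $c'$. Now $S$ is a scaffold. Triangulate the graph and run the algorithm of Section~\ref{sec:scheme} with $\delta=\epsilon^2$ and $k=\lceil2/\epsilon^4\rceil$, so that $\gamma\le\epsilon^2$. For the output $F$ and an optimal solution $O$, Theorem~\ref{thm:additive} gives
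\begin{align*}
c(F)&\le c'(F)+\pi(V\setminus S)\\
&\le c'(O)+\pi(V\setminus S)+2\epsilon^2w(S)+\epsilon^2w(O)\\
&=c(O)+\pi(O\setminus S)+2\epsilon^2w(S)+\epsilon^2w(O)\ \le\ (1+27\epsilon)\,\OPT .
\end{align*}
Replacing $\epsilon$ by $\epsilon/27$ finishes the proof. \qed
\end{proof}

\appendix

\section{The dynamic program}\label{app:dp}

We prove Lemma~\ref{lem:dp}. All faces and corners here are those of $\hat G$. Put $d=2k+2$ and $b=2d+4$.

The \emph{tour} around $T$ is defined as follows. From a corner at a vertex $v$ of $T$, look at the next edge end in clockwise order. If that edge belongs to $T$, follow it to the next corner of the same face. Otherwise cross it to the next corner at $v$. Since $T$ is a tree, this lists all corners at vertices of $T$ in one cyclic sequence. It visits the corners at each vertex in clockwise order, and it crosses each edge end at most once.

Assign to each terminal one corner at its vertex, and order the terminals cyclically by the tour. For a set $\Phi$ of faces, let $X(\Phi)$ be the set of terminals whose corner belongs to a face in $\Phi$.

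A \emph{hierarchy} is a rooted binary tree whose nodes are sets of faces. Its leaves are the single faces, its root is the set of all faces, and each inner node is the disjoint union of its two children. The next lemma uses the classical fundamental-cycle argument~\cite{LT}.

\begin{lemma}\label{lem:hier}
Let $A\supseteq V(T)$ be $d$-shallow. There is a hierarchy in which every node $\Phi$ has the following properties.
\begin{enumerate}
\item[(i)] At most $b-1$ vertices of $A$ lie both on a face in $\Phi$ and on a face outside $\Phi$.
\item[(ii)] $X(\Phi)$ is a union of at most $b$ intervals of the cyclic order.
\end{enumerate}
\end{lemma}
\begin{proof}
Give length $1$ to the vertices of $A$ and length $0$ to all others, and take a shortest-path tree of $\hat G$ from $r$. Each of its fundamental cycles contains at most $2d$ vertices of $A$. The edges outside this tree form a spanning tree of the dual graph, of maximum degree at most three. Root the dual tree at a leaf.

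For a face $f$, let $\Phi_f$ consist of $f$ and its descendants. Unless $f$ is the root, the edges with exactly one side in $\Phi_f$ form a fundamental cycle. Build $\Phi_f$ from $\{f\}$ by adding the sets of its at most two children, one at a time. This defines the hierarchy.

For every node $\Phi$, the edges with exactly one side in $\Phi$ lie in the union of one fundamental cycle and one face boundary. These edges touch at most $2d+3$ vertices of $A$, which proves (i). They have at most $4d+6$ edge ends at vertices of $A$. The tour enters or leaves $\Phi$ only by crossing such an end, which proves (ii). \qed
\end{proof}

\begin{proof}[of Lemma~\ref{lem:dp}]
A \emph{state} is a triple $(X,B,\cP)$. Here $X$ is a union of at most $b$ intervals of terminals, $B$ is a set of at most $b$ vertices of finite weight, and $\cP$ is a partition of $B$. There are $n^{O(k)}$ states. A \emph{witness of value $z$} for the state is a set $J\supseteq B$ such that
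\begin{itemize}
\item each class of $\cP$ lies in one component of $\hat G[J]$;
\item every component of $\hat G[J]$ meets $B$;
\item $w(J\setminus B)+\pi(X\setminus J)\le z$.
\end{itemize}
For each state we store the witness of least value found so far. Witnesses are produced by two rules.

\emph{Start.} Let $f$ be a face and $B$ a set of vertices of finite weight on $f$. Take $X=X(\{f\})$ and let $\cP$ put all of $B$ in one class. Then $B$ is a witness of value $\pi(X\setminus B)$.

\emph{Merge.} Let $(X_i,B_i,\cP_i)$ have a witness $J_i$ of value $z_i$ for $i=1,2$, where $X_1\cap X_2=\emptyset$. Let $\approx$ be the equivalence relation on $B_1\cup B_2$ generated by $\cP_1$ and $\cP_2$. Suppose that $B\subseteq B_1\cup B_2$ meets every class of $\approx$, and let $\cP$ be the restriction of $\approx$ to $B$. If $(X_1\cup X_2,B,\cP)$ is a state, then $J_1\cup J_2$ is a witness for it, of value
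\begin{equation}\label{eq:merge}
z_1+z_2+w\bigl((B_1\cup B_2)\setminus B\bigr).
\end{equation}

The three witness conditions are immediate for both rules, even if $J_1$ and $J_2$ overlap. We apply all starts, and then all possible merges for as many rounds as there are faces. We output the witness for the state with all terminals and $B=\{r\}$. It is a solution whose cost is at most its value.

Now let $F$ be a solution of finite cost such that $A=V(T)\cup F$ is $d$-shallow. The set $F=\{r\}$ is one such solution, by the last paragraph of the proof of Lemma~\ref{lem:shallow} with $W=\{r\}$. Take the hierarchy of Lemma~\ref{lem:hier}. Let $F_\Phi$ be the graph of those vertices and edges of $\hat G[F]$ that lie on faces in $\Phi$. For a leaf, let $B(\Phi)$ be all vertices of $F_\Phi$. For an inner node, let $B(\Phi)$ be the vertices of $F_\Phi$ that equal $r$ or lie on a face outside $\Phi$. Let $\cP(\Phi)$ be the partition of $B(\Phi)$ given by the components of $F_\Phi$. Then $(X(\Phi),B(\Phi),\cP(\Phi))$ is a state.

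The state of a leaf is produced by a start. Let $\Phi$ have children $\Phi_1,\Phi_2$. The graphs $F_{\Phi_1}$ and $F_{\Phi_2}$ share only vertices of $B(\Phi_1)\cap B(\Phi_2)$, so $\approx$ is exactly connectivity in $F_\Phi$. Every component of $F_\Phi$ meets $B(\Phi)$, since a path in $\hat G[F]$ towards $r$ can leave $F_\Phi$ only at a vertex on a face outside $\Phi$. Also $B(\Phi)\subseteq B(\Phi_1)\cup B(\Phi_2)$. Hence the state of $\Phi$ is produced by a merge.

The penalty of a terminal is considered at exactly one leaf, and is charged only if the terminal is outside $F$. A vertex is charged in~\eqref{eq:merge} only when all its faces lie in $\Phi$. It then appears neither at an ancestor of $\Phi$ nor at a node disjoint from $\Phi$, so it is charged at most once. Thus the root state gets value at most $c(F)$. \qed
\end{proof}

\section{The approximation scheme for forest}\label{app:forest}

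An instance of NWSF has node weights and a set $D$ of \emph{demands}, which are pairs of distinct vertices. A set $F$ is feasible if each demand lies in one component of $G[F]$. We minimize $w(F)$. A scaffold is now a connected set containing the ends of all demands, and $r$ is any of its vertices.

There are two new difficulties. A light scaffold need not exist, and the dynamic program must remember which terminals belong to which component. We resolve both with one moat-growing process.

\subsection{Moat growing}

The process is that of Goemans and Williamson~\cite{GW}, with a pruning rule modeled on~\cite{BLM}. Let $H$ be a planar graph with finite weights and a set $Z$ of \emph{seeds}. Initially the seeds are the only bought vertices. The components of the bought set are \emph{moats}. A newly formed moat $X$ is active and has $y_X=0$. Sums over $X$ range over all moats ever formed, which are a laminar family. While some moat is active, each step performs the first applicable action:
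\begin{enumerate}
\item Kill an active moat that satisfies the stopping rule.
\item Buy a vertex $v$ that is adjacent to an active moat and has $\sum_{X:v\in\Gamma(X)}y_X=w(v)$. Together with all adjacent moats it forms a new active moat.
\item Raise $y_X$ at the same rate for all active moats, until 1 or 2 applies.
\end{enumerate}
We use one of two stopping rules.
\begin{itemize}
\item[(P)] Seeds have potentials $\phi\ge0$, and $X$ dies when $\sum_{X'\subseteq X}y_{X'}=\phi(X\cap Z)$.
\item[(N)] For a given integer $q\ge1$, the moat $X$ dies when $|\Gamma(X)|\le q$.
\end{itemize}
With either rule the process has $O(|V(H)|)$ steps and maintains
\begin{equation}\label{eq:dual}
\sum_{X:v\in\Gamma(X)}y_X\le w(v)\qquad\text{for all }v .
\end{equation}

A seed is \emph{alive} at a step if it has not belonged to a dead moat before that step. Live seeds lie in active moats. To prune, go through the purchases in reverse order. Delete a vertex $v$ unless this would disconnect two seeds that were alive when $v$ was bought. Let $F\supseteq Z$ be the result.

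\begin{lemma}\label{lem:moat}
\begin{enumerate}
\item[(i)] $w(F\setminus Z)\le12\sum_Xy_X$.
\item[(ii)] Each component $C$ of $H[F]$ can be assigned a moat $X_C\supseteq C$ that was killed, with the following property. If $C'\ne C$ and $X_C$ died no later than $X_{C'}$, then $C'$ is disjoint from $X_C\cup\Gamma(X_C)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F_\tau$ be the set bought before step $\tau$. Once pruning has handled all purchases from step $\tau$ on, the current set is $F\cup F_\tau$. We make two observations.
\begin{itemize}
\item[(a)] Two seeds that are alive at step $\tau$ and connected in $F\cup F_\tau$ are connected in $F$. Indeed, both were alive at all the purchases still to be handled.
\item[(b)] If $v\in F$ was bought at step $\sigma\ge\tau$, then two seeds alive at step $\sigma$ are connected in $F$ but not in $(F\cup F_\tau)\setminus\{v\}$. Indeed, $v$ was kept because it separates two such seeds in $F\cup F_\sigma$, and (a) applies to them.
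\end{itemize}

For (i) we use a degree count in the manner of~\cite{DHK,Mol}. Consider a raising step $\tau$ with $a$ active moats. In $H[F\cup F_\tau]$, contract each active moat to a \emph{white} vertex, and call the vertices of $F\setminus F_\tau$ \emph{black}. By (b), every black vertex separates two white vertices of its component.

In each component with a white vertex, take a spanning tree and repeatedly delete non-white leaves. All black vertices survive. The resulting forest has at most $a$ vertices of degree three or more. It splits into at most $2a$ paths whose inner vertices are non-white and have degree two.

Let $u$ be a black inner vertex of such a path, and suppose that $u$ has a white neighbor $x$. No other black inner vertex $u'$ of the same path lies between $u$ and $x$ in the tree. Otherwise the edge $ux$ would rejoin the two parts of the tree left by deleting $u'$, and $u'$ would separate no white vertices. So $u$ is the first or last black inner vertex of its path. Hence at most $5a$ black vertices have a white neighbor.

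A simple bipartite planar graph on at most $6a$ vertices has at most $12a$ edges. Therefore $\sum_{X\text{ active}}|\Gamma(X)\cap F|\le12a$. Bought non-seeds satisfy \eqref{eq:dual} with equality, so summing over the raising steps gives
\[
w(F\setminus Z)=\sum_Xy_X\,|\Gamma(X)\cap F|\le12\sum_Xy_X .
\]

For (ii), every component $C$ contains a seed by (b). Let $s_C$ be a seed of $C$ that stays alive longest. Let $X_C$ be the moat in which it dies, at step $\tau$. By (b), no vertex of $C$ is bought after step $\tau$, so $C\subseteq X_C$. If $X_{C'}$ dies no earlier, then $s_{C'}$ is also alive at step $\tau$. If $C'$ met $X_C\cup\Gamma(X_C)$, the two seeds would be connected in $F\cup F_\tau$. By (a) they would be connected in $F$, contradicting $C\neq C'$. \qed
\end{proof}

Rule (P) gives a node-weighted version of the clustering in~\cite{BHM}.

\begin{lemma}\label{lem:cluster}
In polynomial time we can partition $D$ into sets $D_1,\dots,D_p$ and find a scaffold $S_i$ for each $D_i$, such that
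\[
\sum_iw(S_i)\le78\,\OPT/\epsilon,\qquad\sum_i\OPT(D_i)\le(1+\epsilon)\,\OPT .
\]
\end{lemma}
\begin{proof}
Compute a feasible set $F_0$ with $w(F_0)\le6\,\OPT$ by~\cite{DHK}. Contract each of its components to a seed, whose potential is the weight of that component divided by $\epsilon$. Run the process with rule (P). Every moat satisfies $\sum_{X'\subseteq X}y_{X'}\le\phi(X\cap Z)$, with equality if it was killed. In particular, $\sum_Xy_X\le w(F_0)/\epsilon$.

Let $C_1,\dots,C_p$ be the components after pruning. Let $S_i$ be the preimage of $C_i$ in $G$, and let $D_i$ be the demands inside $S_i$. By Lemma~\ref{lem:moat}(i), $\sum_iw(S_i)\le(1+12/\epsilon)\,w(F_0)\le78\,\OPT/\epsilon$.

Let $O$ be optimal, and let $Y$ be a component of its image that contains a seed. Among the $C_i$ that share a seed with $Y$, let $C(Y)$ be the one whose moat died last. Call the seeds of $Y\setminus C(Y)$ \emph{stray}. Each stray seed lies in a moat $X_C$ disjoint from $C(Y)$, by Lemma~\ref{lem:moat}(ii). In particular $Y\not\subseteq X_C$.

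Let $X$ be maximal among these moats. The maximal moats inside $X$ that avoid $Y$ are disjoint. So the $y$-values of all moats inside $X$ that avoid $Y$ sum to at most $\phi((X\setminus Y)\cap Z)$. As $X$ was killed, it follows that
\[
\phi(X\cap Y\cap Z)\le\sum_{X'\subseteq X,\ X'\cap Y\ne\emptyset}y_{X'} .
\]
Every $X'$ in this sum has a neighbor in $Y$, since $Y$ is connected and not contained in $X$. Summing over the maximal moats $X$, which are disjoint, and using~\eqref{eq:dual}, we find that the stray seeds of $Y$ have potential at most $w(Y)$. Hence the components of $F_0$ belonging to stray seeds, over all $Y$, weigh at most $\epsilon\,\OPT$.

To serve $D_i$, take the vertices of $O$ mapped to components $Y$ with $C(Y)=C_i$. Add the components of $F_0$ belonging to stray seeds in $C_i$. A demand of $D_i$ whose seed is stray is served by the second part, and any other by the first. The total weight over all $i$ is at most $(1+\epsilon)\,\OPT$. \qed
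\end{proof}

\subsection{Algorithm}

We solve each instance $(D_i,S_i)$ separately in the triangulated graph and return the union of the solutions. So assume that a scaffold $S$ is given.

We split along cheap pockets as in Section~\ref{sec:scheme}. The inner and outer instances both receive the images of all demands, except those whose ends have been identified. We always combine their solutions by~\eqref{eq:glue}. The result is feasible because the rim is connected. A demand inside $K$ is served by $F_\inn$ and the rim, and a demand outside $K$ by $F_\out$ and the rim. If a demand has exactly one end in $K$, then both ends are joined to the rim.

For firm instances we extend the dynamic program. Regard the two ends of each demand as separate terminals, even when several terminals sit at one vertex. Assign corners and order the terminals as in Appendix~\ref{app:dp}, breaking ties arbitrarily. A terminal of a set $X$ is \emph{open} if its partner is not in $X$. Fix an integer $q\ge1$.

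A state is now $(X,B,\cP,\cQ,\lambda)$, where $X,B,\cP$ are as before. The second partition $\cQ$ of $B$ records the connections promised for the final solution. The map $\lambda$ sends the open terminals of $X$ to $B$, and changes its value at most $b^2q$ times along their cyclic order. There are $n^{O(k^2q)}$ states.

A witness of value $z$ is a set $J\supseteq B$ with $w(J\setminus B)\le z$ such that
\begin{itemize}
\item each class of $\cP$ lies in one component of $\hat G[J]$;
\item after adding a clique on each class of $\cQ$ to $\hat G[J]$, every demand inside $X$ is connected, and every open terminal $x$ is connected to $\lambda(x)$.
\end{itemize}

\emph{Start.} Let $f$ be a face, let $X=X(\{f\})$, and let $B$ be a set of vertices of finite weight on $f$ containing the vertices of $X$. Both partitions put all of $B$ in one class, and $\lambda$ is constant. Then $B$ is a witness of value $0$.

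\emph{Merge.} Take two states with indices $1,2$ and disjoint $X_1,X_2$. Take a third state with $X=X_1\cup X_2$ and $B\subseteq B_1\cup B_2$. On $B_1\cup B_2$, let $\approx$ be generated by $\cP_1,\cP_2$, and let $\sim$ be generated by $\cP_1,\cP_2,\cQ$. We require that
\begin{enumerate}
\item each class of $\cP$ lies in a class of $\approx$, and each class of $\cQ_1$ or $\cQ_2$ lies in a class of $\sim$;
\item $\lambda_1(x_1)\sim\lambda_2(x_2)$ for each demand with ends $x_1\in X_1$ and $x_2\in X_2$;
\item $\lambda_i(x)\sim\lambda(x)$ for each $x\in X_i$ that is open in $X$.
\end{enumerate}
Then $J_1\cup J_2$ is a witness for the third state, with value~\eqref{eq:merge}. Indeed, vertices related by $\sim$ are connected in $\hat G[J_1\cup J_2]$ once the cliques of $\cQ$ are added. So the cliques of $\cQ_1$ and $\cQ_2$ can be replaced by paths, and conditions 2 and 3 supply the remaining connections.

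We run the rules as before and output the witness for the state with all terminals and $B=\emptyset$. It is feasible, and its weight is at most its value.

\subsection{Analysis}

Two disjoint vertex sets $C,C'$ \emph{alternate} $m$ times if the cyclic sequence of terminals in $C\cup C'$ has exactly $m$ places where a terminal in $C$ is followed by one in $C'$. This number is symmetric in $C,C'$, and it does not increase when terminals are omitted.

\begin{lemma}\label{lem:alt}
Let $F_1\subseteq A\subseteq V(\hat G)$, where $A$ has finite weight and contains $V(T)$. There is a set $F$ with $F_1\subseteq F\subseteq A$ and $w(F)\le w(F_1)+12\,w(A)/q$ such that any two components of $\hat G[F]$ alternate at most $q$ times.
\end{lemma}
\begin{proof}
Run the moat process in $H=\hat G[A]$ with seeds $F_1$ and rule (N). Neighborhoods are taken in $H$. Only moats with more than $q$ neighbors grow, so~\eqref{eq:dual} gives $q\sum_Xy_X\le w(A)$. The weight bound follows from Lemma~\ref{lem:moat}(i).

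By Lemma~\ref{lem:moat}(ii), of any two components, one lies in a connected set $X$ with $|\Gamma(X)|\le q$, and the other, $C'$, avoids $X\cup\Gamma(X)$. It suffices to show that $X$ and $C'$ alternate at most $|\Gamma(X)|$ times.

For each place where a terminal in $X$ is followed by one in $C'$, consider the stretch of the tour between their corners. These stretches are disjoint, and each traces a walk in $T\subseteq H$. Let $e$ be the edge by which the walk leaves $X$ for the last time, and let $v\in\Gamma(X)$ be the other end of $e$. Let $e'$ be the edge by which the walk leaves $v$ for the last time. After $e'$, the walk reaches $C'$ while avoiding $X\cup\{v\}$. The stretch contains all corners at $v$ from $e$ clockwise to $e'$.

Suppose that two stretches give the same $v$. Their arcs of corners at $v$ are disjoint. Also $e_1,e_2$ lead into $X$ and $e_1',e_2'$ do not. So $e_1,e_1',e_2,e_2'$ are distinct and appear in this cyclic order around $v$. The edges $e_1,e_2$ and a path in $X$ form a cycle that has $e_1'$ and $e_2'$ on different sides. But the far ends of $e_1'$ and $e_2'$ are connected through the two walks and $C'$, avoiding that cycle. This contradicts planarity, so different stretches give different vertices of $\Gamma(X)$. \qed
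\end{proof}

\begin{lemma}\label{lem:fdp}
On a firm instance, the dynamic program returns a feasible set of weight at most $w(O)+(\gamma+12/q)(w(S)+w(O))$, for every feasible set $O$ of finite weight.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:shallow} to $O$, and then Lemma~\ref{lem:alt}. We get a feasible set $F$ within the stated weight bound, contained in a $d$-shallow set $A\supseteq V(T)$. Any two of its components alternate at most $q$ times.

Take the hierarchy of Lemma~\ref{lem:hier}. Define $F_\Phi$, $B(\Phi)$ and $\cP(\Phi)$ as in Appendix~\ref{app:dp}, but without the special treatment of $r$. Let $\cQ(\Phi)$ be the partition of $B(\Phi)$ given by the components of $\hat G[F]$.

An open terminal $x$ of $X(\Phi)$ lies on a face in $\Phi$, and its partner lies on a face outside $\Phi$. Hence the component of $x$ in $\hat G[F]$ meets $B(\Phi)$. Let $\lambda(x)$ be a fixed representative of that class of $\cQ(\Phi)$. There are at most $b$ classes, and each ordered pair of them causes at most $q$ changes of $\lambda$. So we have defined a state, which for a leaf is produced by a start.

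Let $\Phi$ have children $\Phi_1,\Phi_2$. As before, $\approx$ is connectivity in $F_\Phi$. Moreover, $\sim$ is exactly connectivity in $\hat G[F]$. To see this, take a path in $\hat G[F]$ between two vertices of $B(\Phi_1)\cup B(\Phi_2)$. It splits into subpaths in $F_{\Phi_1}$ with ends in $B(\Phi_1)$, subpaths in $F_{\Phi_2}$ with ends in $B(\Phi_2)$, and subpaths using no edge of $F_\Phi$ with ends in $B(\Phi)$. Their ends are related by $\cP(\Phi_1)$, $\cP(\Phi_2)$ and $\cQ(\Phi)$, respectively. The converse inclusion is clear.

Conditions 1--3 now hold because $F$ is feasible. Each vertex of $F$ is charged at most once, so the root state gets value at most $w(F)$. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:forest}]
Take $\delta=\epsilon^2$, $k=\lceil2/\epsilon^4\rceil$ and $q=\lceil12/\epsilon^2\rceil$. Then $\gamma+12/q\le2\epsilon^2$.

At each split the rim weighs less than $\delta\,w(S_\inn)$. The images of a feasible set $O$ are feasible for the inner and outer instances. Their weights sum to at most $w(O)$, and the weights of the two scaffolds sum to at most $w(S)$. By induction and Lemma~\ref{lem:fdp}, the solution found for $D_i$ has weight at most
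\[
\OPT(D_i)+\epsilon^2w(S_i)+2\epsilon^2\bigl(w(S_i)+\OPT(D_i)\bigr).
\]
By Lemma~\ref{lem:cluster}, these bounds sum to $(1+O(\epsilon))\,\OPT$. The running time is $n^{O(k^2q)}=n^{O(1/\epsilon^{10})}$. Rescaling $\epsilon$ completes the proof. \qed
\end{proof}

\end{document}
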